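# The Stahl–Totik mass-density criterion is necessary, and a conjecture of Erdős

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compactly supported measure μ in the plane is regular in the sense of Stahl and Totik if and only if, for some $L$, the capacity of $\{z:\mu(B(z,r))\ge r^L\}$ tends to the capacity of the support as $r\to0$. The same holds in $\mathbb C^d$, and this characterizes Bernstein–Markov measures with regular support. For Frostman measures we show that the $n$-th roots of the norms of the monic orthogonal polynomials always converge to the minimal carrier capacity. This proves a conjecture of Erdős on bounded weights. We also find the exact threshold at which Ullman's criterion stops being necessary for regularity.

## 1. Introduction

Let μ be a finite positive Borel measure on ℂ with compact infinite support $K$. Let $\kappa_n$ be the $L^2(\mu)$ norm of its monic orthogonal polynomial of degree $n$. A *carrier* is a Borel set of full measure, and $c_\mu$ is the infimum of the logarithmic capacities of carriers. One always has
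$$c_\mu\le\liminf\kappa_n^{1/n}\le\limsup\kappa_n^{1/n}\le\operatorname{cap}K .$$
The measure is *regular* if $\kappa_n^{1/n}\to\operatorname{cap}K$. This is the basic hypothesis in the theory of general orthogonal polynomials [ST, Si]. With $B(z,r)$ the closed ball, put
$$E(r,L)=\{z:\ \mu(B(z,r))\ge r^L\}.$$

### Two problems and what was known

**Problem 1.** *Characterize regularity by the size of the measure* (see [To1] and [BLPW, §3]).

Sufficient conditions go back to Erdős and Turán [ET]. Ullman's criterion [Ul] is $c_\mu=\operatorname{cap}K$. The more general criterion Λ\* of Stahl and Totik [ST, Theorem 4.2.3] says that, if $K$ is regular for the Dirichlet problem, it suffices that
$$\lim_{r\to0}\operatorname{cap}E(r,L)=\operatorname{cap}K\quad\text{for some }L .$$
Bloom and Levenberg [BL] extended this to $\mathbb C^d$.

The known necessary condition [ST, Theorem 4.2.8] concerns intervals, and has the much smaller threshold $e^{-\eta/r}$ in place of $r^L$. Bloom, Levenberg, Piazzon and Wielonsky [BLPW, §3] point out this gap. They also note that no Bernstein–Markov measure with regular support is known to violate Λ\*.

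**Problem 2 (Erdős; see [EF, To2]).** For a Borel weight $w\ge0$ on $[-1,1]$ put
$$c(w)=\lim_{\varepsilon\to0}\ \inf\{\operatorname{cap}(\{w>0\}\setminus Y):\ Y\text{ Borel},\ |Y|<\varepsilon\}.$$
*If $w$ is bounded, do the zeros of the orthogonal polynomials have the arcsine limit distribution exactly when $c(w)=1/2$?*

Sufficiency follows from Ullman's criterion, so the question is necessity. It fails for general integrable weights, by an example of Totik [BLPW, Be]. For bounded densities with respect to the volume of a complex manifold, related asymptotics are due to Finski [Fi]. For area measure on a planar compact set, see Ransford [Ra2]. Weights on the real line are singular with respect to area.

### New results

From now on μ is a finite measure on $\mathbb C^d$ with compact, non-pluripolar support $K$. (In the plane, if $\operatorname{cap}K=0$, both regularity and Λ\* hold trivially.)

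Let $\mathcal L$ be the class of plurisubharmonic (psh) functions $u\not\equiv-\infty$ with $u\le\log^+|z|+O(1)$. Let $V_X^*$ be the upper regularization of $\sup\{u\in\mathcal L:u\le0\text{ on }X\}$, and write $V=V_K^*$. Put
$$b_n(z)=\tfrac1n\log\max\{|P(z)|:\ \deg P\le n,\ \|P\|_{L^2(\mu)}\le1\}.$$

Call μ *regular* if $\limsup b_n\le V$ everywhere. For $d=1$ this agrees with the definition above [ST, §3.2; Si, Theorem 1.10]. If $V$ is continuous, then by the Bernstein–Walsh inequality and Hartogs' lemma it is equivalent to the *Bernstein–Markov property*
$$\max_K|P|\le e^{o(n)}\|P\|_{L^2(\mu)}\qquad(\deg P\le n).$$

Let Cap be the Bedford–Taylor capacity relative to an open ball $\Omega\supset K$. When $d=1$, Cap may also be read as logarithmic capacity.

**Theorem 1.** *Suppose $K$ can be covered by $O(r^{-\Delta})$ balls of radius $r$. (One can always take $\Delta=2d$, and $\Delta=d$ if $K\subset\mathbb R^d$.) The following are equivalent.*

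*(a) μ is regular.*

*(b) $\lim_{r\to0}\operatorname{Cap}E(r,L)=\operatorname{Cap}K$ for some $L>0$.*

*(c) The same holds for every $L>\Delta$.*

The implication (a)⇒(c) is new even for an interval. The implication (b)⇒(a) extends [ST, BL] to arbitrary supports. The range of $L$ is sharp: $E(r,1)$ is empty for $dx/4$ on $[-1,1]$.

The criterion is sometimes stated with the centres $z$ restricted to $K$. We settle that version too. Write $u^{[r]}(z)=\max_{B(z,r)}u$, and let $\mathcal L_M$ consist of the psh functions with $-M\le u\le M+\log^+|z|$. A compactly supported measure λ has *property (F)* if there is $\alpha>0$ such that, for every $M$,
$$\int(u^{[r]}-u)\,d\lambda\le C_Mr^\alpha\qquad(u\in\mathcal L_M,\ 0<r<1).\tag{F}$$

This is a variant of the Hölder continuity of measures studied in [DN]. By Lemma 5.1 it holds for every planar *Frostman measure*, meaning $\lambda(B(z,r))\le Cr^a$ for some $a>0$. It also holds for compactly supported $L^p$ densities, $p>1$, on $\mathbb R^d$ or $\mathbb C^d$.

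**Theorem 2.** *(i) Suppose $K$ is the support of a measure λ with property (F) such that $\lambda(B(x,r))\ge r^\beta$ for some β, all $x\in K$ and all small $r$. Then Theorem 1 holds with $E(r,L)\cap K$ in place of $E(r,L)$. This covers finite unions of intervals, Ahlfors regular planar sets, and closures of bounded Lipschitz domains in $\mathbb R^d$ or $\mathbb C^d$.*

*(ii) There is a planar Bernstein–Markov measure with continuous $V$ such that $\limsup_{r\to0}\operatorname{cap}(E(r,L)\cap K)<\operatorname{cap}K$ for every $L$.*

If μ does not charge pluripolar sets, let $U$ be the largest function in $\mathcal L$ with $U\le0$ μ-a.e. Then $U\ge V$, and μ is called *determining* if $U=V$.

**Theorem 3.** *If μ has property (F), then $b_n\to U$ outside a pluripolar set. Hence μ is regular if and only if it is determining. In particular, every planar Frostman measure satisfies*
$$\lim_{n\to\infty}\kappa_n^{1/n}=c_\mu .$$

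**Corollary 4 (Erdős's conjecture).** *Let $0\le w\in L^p[-1,1]$ be nonzero, with $1<p\le\infty$. Then $\kappa_n^{1/n}\to c(w)$, and the zeros of the orthogonal polynomials have a limit distribution. It is the arcsine distribution if and only if $c(w)=1/2$.*

**Theorem 5.** *Let $H:[0,\infty)\to[0,\infty)$ be nondecreasing, with $H(t)\ge3\log t$ for large $t$. Consider planar measures satisfying*
$$\mu(B(z,e^{-t}))\le Ce^{-H(t)}\qquad(z\in\mathbb C,\ t\ge0).\tag{1}$$

*(i) If $\int_1^\infty H(t)t^{-2}dt=\infty$, then $\liminf\kappa_n^{1/n}=c_\mu$. So Ullman's criterion is necessary and sufficient for regularity.*

*(ii) If the integral converges, there are regular absolutely continuous measures with support $[-1,1]$ that satisfy (1) and have $c_\mu$ arbitrarily small.*

### The idea

The approach comes from Poltoratski's proof that a Frostman measure has exponential type $0$ or $\infty$ [Po]. He detects incompleteness of exponentials by nodes of nearly optimal energy whose neighbourhoods have masses that are not too small *on a logarithmic scale*. A Frostman bound converts mass into length. Since $\log|I|^\alpha=\alpha\log|I|$, the exponent is immaterial, and the criterion improves itself.

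Here the nodes are balls of radius $r$, and we test them with polynomials of degree comparable to $\log(1/r)$ rather than $1/r$. Lemma 3.2 says that the exponent is again immaterial. Theorems 1, 3 and 5 are counterparts of Poltoratski's type formula, type alternative and growth theorem. In place of his Beurling–Malliavin techniques we use the Ohsawa–Takegoshi theorem, in the manner of Demailly [De].

## 2. Preliminaries

Write $N(X,r)=\bigcup_{x\in X}B(x,r)$, and fix $\mathbb B=B(0,R)\supset N(K,1)$. "Quasi-everywhere" (q.e.) means outside a pluripolar set. Convergence of psh functions is in $L^1_{\rm loc}$ unless stated otherwise. We use these standard facts [BT, Kl].

**(P1)** Every $u\in\mathcal L$ satisfies $u\le\max_{\mathbb B}u+\log^+|z|$, and $\{u\in\mathcal L:\max_{\mathbb B}u=0\}$ is compact. If $u_k\to u$, then the $u_k$ are locally uniformly bounded above, $\limsup u_k=u$ q.e., and $\limsup u_k(z_k)\le u(z)$ whenever $z_k\to z$.

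**(P2)** Every pluripolar set lies in $\{\psi=-\infty\}$ for some $\psi\in\mathcal L$ with $\psi\le0$ on $\mathbb B$. The function $V\in\mathcal L$ vanishes q.e. on $K$. If $u\in\mathcal L$ and $u\le c$ q.e. on $K$, then $u\le c+V$.

**(P3)** $u^{[r]}(z)$ is psh in $z$ and convex in $\log r$.

Let $K_0=K\cap\{V=0\}$. For $u\in\mathcal L$, let $m(u)$ be the least $c$ such that $u\le c$ q.e. on $K$. By (P2),
$$u\le m(u)+V,\qquad m(u)=\sup_{K_0}u .\tag{2}$$

**Lemma 2.1.** *Let $u\in\mathcal L$, $u(z_0)>-\infty$ and $n\ge1$. There is a polynomial $P$ of degree at most $n$ with*
$$P(z_0)=e^{nu(z_0)},\qquad |P(x)|\le Cr^{-d}e^{nu^{[r]}(x)}\quad(x\in K,\ 0<r\le1),$$
*where $C$ depends only on $K$ and $z_0$.*

*Proof.* The Ohsawa–Takegoshi theorem for extension from a point [OT, Oh] states the following. If φ is psh on $\mathbb C^d$ and $\varphi(z_0)>-\infty$, there is an entire $P$ with $P(z_0)=e^{\varphi(z_0)}$ and
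$$\int_{\mathbb C^d}|P|^2e^{-2\varphi}(1+|z-z_0|^2)^{-d-1/2}\le C_d .$$
Take $\varphi=nu$. The mean value inequality on $B(z,|z|)$ gives $P(z)=O(|z|^{n+1/2})$, so $P$ is a polynomial of degree at most $n$. The mean value inequality on $B(x,r)$ gives the stated bound. ∎

## 3. Full and deficient sequences

Consider sets $X_k\subset N(K,\varepsilon_k)$ with $\varepsilon_k\to0$. Call $(X_k)$ *deficient* if, along a subsequence, there are $u_k\to u$ in $\mathcal L$ and $\eta>0$ such that
$$u_k\le m(u)-\eta\quad\text{on }X_k .$$
Otherwise call it *full*. Deficiency passes to subsets.

It makes no difference to require the inequality only q.e. on $X_k$. Indeed, take ψ from (P2) for the union of the exceptional sets, replace $u_k$ by $(1-1/k)u_k+\psi/k$, and halve η.

A *witness* for $(X_k)$ is a convergent sequence $v_k\to v$ in some $\mathcal L_M$, indexed by a subsequence, such that for some $\eta>0$
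$$v_k\le-\eta\ \text{ on }X_k,\qquad m(v)=\max_Kv=0 .$$
By (P1), a witness satisfies
$$\sup_{N(K,\rho_k)}v_k\le o(1)\quad\text{whenever }\rho_k\to0.\tag{3}$$

The first lemma disposes of the irregular points of $K$.

**Lemma 3.1.** *Let $u_k\to u$ in $\mathcal L$ and $\eta>0$. Suppose that $\limsup u_k(z_k)\le m(u)-\eta$ along every subsequence on which points $z_k\in X_k$ converge to a point of $K_0$. Then $(X_k)$ has a witness. In particular, a sequence is deficient if and only if it has a witness.*

*Proof.* We may assume $m(u)=0$. Take ψ from (P2) for the set $K\setminus K_0$. There is $x_0\in K$ with $u(x_0)>-\eta/8$ and $\psi(x_0)>-\infty$. Choose $0<\delta\le1/4$ with $\delta\psi(x_0)>-\eta/8$, and put
$$\tilde u_k=(1-\delta)u_k+\delta\psi,\qquad \tilde u=(1-\delta)u+\delta\psi .$$
Since $\tilde u=-\infty$ on $K\setminus K_0$, we have $\max_K\tilde u=m(\tilde u)\ge-\eta/4$.

Suppose $z_k\in X_k$ converge along a subsequence to $x\in K$. If $x\in K_0$, then $\limsup\tilde u_k(z_k)\le-3\eta/4$ by hypothesis. Otherwise this upper limit is $-\infty$ by (P1). So $v_k=\max(\tilde u_k-m(\tilde u),-\eta)$ is at most $-\eta/3$ on $X_k$ for large $k$, and is a witness. ∎

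**Lemma 3.2.** *Let $G_k\subset K$, $r_k\to0$ and $A>0$. Then $(N(G_k,r_k))$ is full if and only if $(N(G_k,r_k^A))$ is full.*

*Proof.* It suffices to treat $A>1$, and to show that deficiency passes from the smaller sets to the larger. Let $v_k$ be a witness for $(N(G_k,r_k^A))$. Put $\theta=1/(2A-1)$, so that $\theta A+(1-\theta)/2=1$. By (P3) and (3), uniformly for $x\in G_k$,
$$v_k^{[r_k]}(x)\le\theta\,v_k^{[r_k^A]}(x)+(1-\theta)\,v_k^{[\sqrt{r_k}]}(x)\le-\theta\eta+o(1).$$
Since $m(v)=0$, the larger sets are deficient. ∎

For subsets of a regular $K$, the next lemma is a form of the capacity convergence theorem of [BL].

**Lemma 3.3.** *A sequence of compact sets $X_k\subset N(K,\varepsilon_k)$ is full if and only if $\operatorname{Cap}X_k\to\operatorname{Cap}K$.*

*Proof.* Both capacities are continuous along decreasing sequences of compact sets. Hence $\limsup\operatorname{Cap}X_k\le\operatorname{Cap}K$.

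**Logarithmic capacity.** Suppose $\operatorname{cap}X_k<c<\operatorname{cap}K$ along a subsequence. By the Fekete–Szegő theorem there are monic polynomials $T_k$, with zeros in $\mathbb B$, such that
$$u_k:=(\deg T_k)^{-1}\log|T_k|\le\log c\quad\text{on }X_k .$$
Along a further subsequence, $u_k\to u=\int\log|\cdot-\zeta|\,d\sigma(\zeta)$ for a probability measure σ. Letting $z\to\infty$ in (2) gives $m(u)\ge\log\operatorname{cap}K$. So $(X_k)$ is deficient.

Conversely, suppose $\operatorname{cap}X_k\to\operatorname{cap}K$. The equilibrium measures of $X_k$ converge to that of $K$, by lower semicontinuity of the energy and uniqueness of its minimizer. Hence $V^*_{X_k}\to V$. A witness would satisfy $v_k\le V_{X_k}^*-\eta$. Then $v\le V-\eta$, contrary to $m(v)=0$.

**Bedford–Taylor capacity.** Let $h_k$ and $g$ be the regularized relative extremal functions of $X_k$ and $K$ in Ω. They take values in $[-1,0]$, and equal $-1$ q.e. on the respective sets. They tend to $0$ at $\partial\Omega$, uniformly for large $k$. The measures $\nu_k=(dd^ch_k)^d$ and $\nu=(dd^cg)^d$ are carried by $X_k$ and $K$, do not charge pluripolar sets, and have masses $\operatorname{Cap}X_k$ and $\operatorname{Cap}K$ [BT].

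*Suppose $(X_k)$ is full.* We pass to subsequences freely. The sets $X_k$ are eventually non-pluripolar, since otherwise $u_k=0$ would show deficiency in the q.e. form.

Put $W_k=V^*_{X_k}$ and $c_k=\max_{\mathbb B}W_k\ge0$, and assume $W_k-c_k\to u$. Fullness gives $\liminf(-c_k)\ge m(u)$. So we may assume $W_k\to W$ with $m(W)\le0$, and also $h_k\to h$ in Ω.

The $X_k$ lie in a fixed smaller ball concentric with Ω. Hence $W_k\ge\gamma$ on $\partial\Omega$ for a fixed $\gamma>0$, and therefore $\gamma(1+h_k)\le W_k$ in Ω [Kl, §5.3]. It follows that $h=-1$ q.e. on $K$, so $h\le g$.

The functions $\tilde h_k=(\sup_{j\ge k}h_j)^*\ge h_k$ decrease to $h$. The comparison principle and monotone convergence of Monge–Ampère measures give
$$\liminf\operatorname{Cap}X_k\ge\liminf\int_\Omega(dd^c\tilde h_k)^d\ge\int_\Omega(dd^ch)^d\ge\operatorname{Cap}K .$$

*Suppose $\operatorname{Cap}X_k\to\operatorname{Cap}K$*, and that $v_k\to v$ is a witness. Put
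$$a_j=\int_\Omega(h_k-g)\,(dd^cg)^j\wedge(dd^ch_k)^{d-j},\qquad0\le j\le d .$$
Integration by parts is valid for bounded psh functions with zero boundary values and finite Monge–Ampère mass [Ce]. It gives
$$a_0\le a_1\le\dots\le a_d,\qquad\sum_ja_j=\operatorname{Cap}K-\operatorname{Cap}X_k\to0 .$$
For every $\delta>0$,
$$0\le-a_0=\int(1+g)\,d\nu_k\le\delta\operatorname{Cap}X_k+\operatorname{Cap}\big(N(K,\varepsilon_k)\cap\{g\ge\delta-1\}\big).$$
The last sets are compact and shrink to a pluripolar set. So $a_0\to0$, and consequently $a_d=\int(1+h_k)\,d\nu\to0$. Along a subsequence, $h_k\to-1$ ν-a.e.

For a small fixed $c>0$ we have $c(v_k+\eta)-1\le h_k$ in Ω, by the definition of $h_k$. By (P1), the nonpositive bounded psh function $c(v+\eta)-1$ is at most $g$ ν-a.e. By the domination principle it is at most $g$ throughout Ω. Thus $v\le-\eta$ q.e. on $K$, contrary to $m(v)=0$. ∎

## 4. Proof of Theorem 1

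The set $E(r,L)$ is compact and lies in $N(K,r)$. By Lemma 3.3, its capacity converges to that of $K$ exactly when $(E(r_k,L))$ is full for every sequence $r_k\to0$. The implication (c)⇒(b) is trivial.

**(a)⇒(c).** Let $L>\Delta$ and $r_k\to0$. Put
$$G_k=\{x\in K:\ \mu(B(x,r_k/2))\ge r_k^L\}.$$
Since $N(G_k,r_k/2)\subset E(r_k,L)$, it is enough to show that
$$(N(G_k,r_k/2))\ \text{is full}.\tag{4}$$

Cover $K$ by $O(r_k^{-\Delta})$ balls of radius $r_k/4$. Any of them that meets $K\setminus G_k$ has mass less than $r_k^L$. So for large $k$,
$$\mu(K\setminus G_k)\le Cr_k^{L-\Delta}\le\rho_k^{2d+2},\qquad\text{where }\rho_k=(r_k/2)^{(L-\Delta)/(2d+3)} .$$

If (4) fails, then by Lemmas 3.2 and 3.1 there is a witness $v_k\to v$ for $(N(G_k,\rho_k))$. Thus $v_k^{[\rho_k]}\le-\eta$ on $G_k$. By (3), $v_k^{[\rho_k]}\le o(1)$ on $K$.

Fix $z_0\in\mathbb C^d$. Apply Lemma 2.1 to $v_k$, with radius $\rho_k$ and degree
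$$n=\big\lceil(d+1)\eta^{-1}\log(1/\rho_k)\big\rceil .$$
The resulting polynomial satisfies
$$\|P\|^2_{L^2(\mu)}\le C\rho_k^{-2d}\big(\mu(K)e^{-2n\eta}+\rho_k^{2d+2}e^{o(n)}\big)\le\rho_k^2e^{o(n)} .$$
Therefore $b_n(z_0)\ge v_k(z_0)+\eta/(d+1)-o(1)$.

Regularity now gives $\limsup v_k\le V-\eta/(d+1)$ everywhere. By (P1), $m(v)\le-\eta/(d+1)$, a contradiction.

**(b)⇒(a).** Suppose μ is not regular, and let $L>0$. There are $z_0$, $\eta>0$, $n_k\to\infty$ and polynomials $P_k$ of degree at most $n_k$ with
$$\|P_k\|_{L^2(\mu)}=1,\qquad n_k^{-1}\log|P_k(z_0)|\ge V(z_0)+\eta .$$
Put $u_k=n_k^{-1}\log|P_k|-c_k$, with $c_k$ chosen so that $\max_{\mathbb B}u_k=0$. We may assume $u_k\to u$. By (P1) and (2), $\limsup u_k(z_0)\le m(u)+V(z_0)$. Hence
$$\limsup(-c_k)\le m(u)-\eta .$$

Let $\theta=\eta/L$ and $r_k=e^{-\theta n_k}$. If $z\in E(r_k,L)$, then $|P_k|\le r_k^{-L/2}=e^{\eta n_k/2}$ at some point of $B(z,r_k)$. Cauchy's estimate for the gradient gives
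$$|P_k(z)|\le e^{\eta n_k/2}+C\sqrt{r_k}\max_{B(z,\sqrt{r_k})}|P_k| .$$
So if $z_k\in E(r_k,L)$ converge along a subsequence to $x\in K_0$, then by (P1)
$$\limsup u_k(z_k)\le\max\{m(u)-\eta/2,\ u(x)-\theta/2\}\le m(u)-\tfrac12\min(\eta,\theta).$$
By Lemma 3.1, $(E(r_k,L))$ is deficient. Thus (b) fails. ∎

## 5. Frostman measures

**Lemma 5.1.** *Compactly supported planar Frostman measures, and products of $d$ such measures, have property (F). If λ has (F), then so does $w\lambda$ for $0\le w\in L^p(\lambda)$, $p>1$. A measure with (F) does not charge pluripolar sets.*

*Proof.* Let $d=1$, $\lambda(B(z,r))\le Cr^a$, $u\in\mathcal L_M$ and $r\le1/4$. Let $\bar u(x)$ be the mean of $u$ over the circle of radius $\sqrt r$ about $x$. The Poisson kernel bound for the nonnegative function $u+M$ gives $u^{[r]}\le\bar u+C_M\sqrt r$ on $\operatorname{supp}\lambda$. The Riesz measure σ of $u$ has mass at most $1$, so Jensen's formula gives
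$$\int(\bar u-u)\,d\lambda=\iint\log^+\frac{\sqrt r}{|x-\zeta|}\,d\lambda(x)\,d\sigma(\zeta)\le Cr^{a/2}.$$
This proves (F).

For a product, replace the ball by a polydisc and take the supremum in one variable at a time. The intermediate functions lie in a fixed $\mathcal L_{M'}$, so the planar estimate and Fubini's theorem apply at each step.

The claim about $w\lambda$ follows from Hölder's inequality, because $0\le u^{[r]}-u\le C_M$ on the support.

Finally, let $\psi\in\mathcal L$. Apply (F) to $\max(\psi/j,-1)$ and let $j\to\infty$. Fatou's lemma gives $\lambda\{\psi=-\infty\}\le Cr^\alpha$ for all $r$. ∎

### The upper bound

This subsection is standard (compare [ST, GLZ]). Assume only that μ does not charge pluripolar sets.

The family $\{u\in\mathcal L:u\le0\ \mu\text{-a.e.}\}$ is bounded above on $\mathbb B$. Otherwise (P1) would give a function in $\mathcal L$ equal to $-\infty$ μ-a.e. By Choquet's lemma, and because negligible sets are pluripolar, the regularized supremum $U$ belongs to the family. So $U\ge0$, and $S=K\cap\{U=0\}$ is a carrier.

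We claim that
$$\limsup b_n\le U\quad\text{everywhere}.\tag{5}$$
We have $b_n\in\mathcal L$ and $\int e^{2nb_n}d\mu=\binom{n+d}d$. Hence $\limsup b_n\le0$ μ-a.e., by the Borel–Cantelli lemma. Any subsequence has a further one along which $c_n=\max_{\mathbb B}b_n\to c\in[0,\infty]$ and $b_n-c_n\to u$. By (P1), $u\le-c$ μ-a.e. So $c<\infty$, and $\limsup b_n\le u+c\le U$ along that subsequence. This proves (5).

Now let $d=1$. Choose a carrier inside $S$ that has capacity $c_\mu$ and is an increasing union of compact sets $F_j$. The Green functions $V^*_{F_j}\ge U$ decrease to a function that vanishes μ-a.e., hence to $U$. Taking a weak limit ω of the equilibrium measures of $F_j$, we get
$$U(z)=\int\log|z-\zeta|\,d\omega(\zeta)-\log c_\mu .\tag{6}$$
Here ω is a probability measure on $K$. It has finite energy because $U\ge0$.

The zeros of the orthogonal polynomials lie in $\mathbb B$, and $\kappa_{n+1}\le R\kappa_n$. Since $e^{2nb_n}$ is the sum of the squared moduli of the orthonormal polynomials of degree at most $n$,
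$$\frac{(|z|-R)^n}{\kappa_n}\le e^{nb_n(z)}\le\sqrt{n+1}\,\frac{(|z|+R)^n}{\kappa_n}\qquad(|z|>R).\tag{7}$$

### Proof of Theorem 3

We first construct $\psi\in\mathcal L$, with $\psi\le0$ on $\mathbb B$, such that for every $J$
$$U^{[r]}\to0\ \text{ uniformly on }S\cap\{\psi>-J\}\quad\text{as }r\to0.\tag{8}$$

By quasicontinuity [BT], there are open sets $O_j\subset N(K,1/2)$, of capacity as small as we please, such that the restriction of $U$ to $K\setminus O_j$ is continuous. The Alexander–Taylor inequality [AT] gives $\max_{\mathbb B}V^*_{O}\ge c\,(\operatorname{Cap}O)^{-1/d}$, with capacity taken relative to the interior of $\mathbb B$. So we can arrange that
$$\psi_j:=V^*_{O_j}-\max_{\mathbb B}V^*_{O_j}\le-4^j\quad\text{on }O_j .$$
By (P1), $\psi=\sum_{j\ge1}2^{-j}\psi_j$ belongs to $\mathcal L$, and $\psi\le-2^j$ on $O_j$. If $2^j\ge J$, the set in (8) lies in $S\setminus O_j$. This is a compact subset of the open set $\{U<\varepsilon\}$ for every $\varepsilon>0$, which proves (8).

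Fix $z_0$ with $\psi(z_0)>-\infty$, and fix $0<\varepsilon<1$. Let $M=1+\max_{\mathbb B}U$. With α from (F), choose $A>1$ and then $J$ so that
$$A\alpha\varepsilon\ge2M,\qquad\varepsilon(J-1)/A\ge M .$$
Put
$$\phi=\max(\psi,-J),\qquad u=(1-\varepsilon)U+\varepsilon\phi,\qquad r=e^{-\varepsilon n}.$$
By (F), the set $Z=\{x\in K:\phi^{[r^A]}(x)>\phi(x)+1\}$ has measure at most $Cr^{A\alpha}\le Ce^{-2Mn}$. On $Z$ we use the bound $u^{[r]}\le M$.

For $x\in S\setminus Z$ and large $n$ there are two cases.

- If $\psi(x)>-J$, then $u^{[r]}(x)\le\varepsilon$ by (8).
- If $\psi(x)\le-J$, then $\phi^{[r^A]}(x)\le1-J$ and $\phi^{[1]}(x)\le0$. By (P3), $\phi^{[r]}(x)\le(1-J)/A$. Hence $u^{[r]}(x)\le0$.

It follows that $\int e^{2nu^{[r]}}d\mu\le Ce^{2\varepsilon n}$. Lemma 2.1 now gives
$$\liminf b_n(z_0)\ge(1-\varepsilon)U(z_0)+\varepsilon\psi(z_0)-(d+1)\varepsilon .$$
Let $\varepsilon\to0$. Together with (5), this shows that $b_n\to U$ on $\{\psi>-\infty\}$.

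If μ is regular, then $U\le V$ q.e., so $U=V$. The converse follows from (5). For $d=1$, letting $z\to\infty$ through points of convergence in (6) and (7) gives $\kappa_n^{1/n}\to c_\mu$. ∎

### Proof of Corollary 4

The measure $\mu=w\,dx$ is Frostman by Hölder's inequality. We check that $c(w)=c_\mu$. Every carrier contains $\{w>0\}$ up to a null set, so $c(w)\le c_\mu$.

Conversely, choose $Y_j$ with $|Y_j|<2^{-j}$ and $\operatorname{cap}(\{w>0\}\setminus Y_j)\le c(w)+1/j$. The sets $\{w>0\}\setminus\bigcup_{j\ge k}Y_j$ have capacity at most $c(w)$ and increase to a carrier. So $c_\mu\le c(w)$, and Theorem 3 gives $\kappa_n^{1/n}\to c(w)$.

Let σ be a weak limit of the normalized zero counting measures. By (5),
$$\int\log|z-\zeta|\,d\sigma(\zeta)-\log c_\mu\le U(z)\qquad(z\notin[-1,1]).$$
By (6), the difference of the two sides is harmonic off $[-1,1]$, including at infinity, where it vanishes. So it vanishes identically, and $\sigma=\omega$.

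If $c_\mu=1/2$, the same argument applied to $V^*_{[-1,1]}\le U$ shows that ω is the arcsine measure. If ω is the arcsine measure, then $U=-\log(2c_\mu)$ on $[-1,1]$. Since $U=0$ μ-a.e., this forces $c_\mu=1/2$. ∎

## 6. Proof of Theorem 5

**(i)** By (1), μ has finite energy, so it does not charge polar sets. Thus (5)–(7) hold, and it suffices to prove that $\limsup b_n(z_0)\ge U(z_0)$ for $|z_0|\ge R+1$.

With ω as in (6), put
$$\omega_x(s)=\omega(B(x,e^{-s})),\qquad f(s)=(\omega\times\omega)\{(x,y):|x-y|\le2e^{-s}\},$$
$$Q(\tau)=2\sqrt\tau\int_0^\tau\sqrt s\,f(s)\,ds .$$
Since ω has finite energy, Fubini's theorem gives
$$\int_0^\infty Q(\tau)\tau^{-2}d\tau=4\int_0^\infty f(s)\,ds<\infty .$$
The corresponding integral of $H$ diverges. So $Q(\tau)=o(H(\tau))$ along some sequence $\tau\to\infty$. We work along this sequence.

Fix $\varepsilon>0$. Put $M=1+\max_{\mathbb B}U$, $n=\lfloor H(\tau)/(4M)\rfloor$, $t=\varepsilon n$ and $r=e^{-t}$. Define
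$$Z=\Big\{x\in K:\int_\tau^\infty\omega_x(s)\,ds>\varepsilon\Big\},\qquad D=\Big\{x\in K:\int_t^\tau\omega_x(s)\,ds>\varepsilon\Big\},$$
with $D=\emptyset$ if $t\ge\tau$.

*The set $Z$ has small mass.* By Fubini's theorem, (1) and the integrability of $e^{-H/2}$,
$$\mu(Z)\le C\varepsilon^{-1}\int_\tau^\infty e^{-H(s)}ds\le C_\varepsilon e^{-H(\tau)/2}\le C_\varepsilon e^{-2Mn}.$$

*The set $D$ is covered by few discs.* Take a maximal set $x_1,\dots,x_I\in D$ with mutual distances greater than $2r$. For $s\ge t$ the discs $B(x_i,e^{-s})$ are disjoint, so $\sum_i\omega_{x_i}(s)^2\le f(s)$. By the Cauchy–Schwarz inequality,
$$I\varepsilon^2\le\sum_i\Big(\int_t^\tau s^{-1/2}ds\Big)\Big(\int_t^\tau\sqrt s\,\omega_{x_i}(s)^2ds\Big)\le Q(\tau)=o(n).$$
Let $q(z)=\prod_i(z-x_i)^{\lceil M/\varepsilon\rceil}$. Then $\deg q=o(n)$ and $|q(z_0)|\ge1$. Also $|q|\le e^{o(n)}$ on $K$. Each point of $D$ is within $2r$ of some $x_i$, so $|q|\le e^{-Mn+o(n)}$ on $D$.

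*On the rest of $S$, $U$ is small nearby.* Let $x\in S\setminus(Z\cup D)$. By Jensen's formula, the mean of $U$ over the circle of radius $r$ about $x$ equals $\int_t^\infty\omega_x(s)\,ds\le2\varepsilon$. Since $U\ge0$, the Poisson kernel bound gives $U^{[r/2]}(x)\le6\varepsilon$.

Take $P$ from Lemma 2.1 with $u=U$ and radius $r/2$. The three estimates give
$$\|Pq\|_{L^2(\mu)}\le e^{7\varepsilon n+o(n)},\qquad|(Pq)(z_0)|\ge e^{nU(z_0)},\qquad\deg(Pq)\le n+o(n).$$
Hence $\limsup b_n(z_0)\ge U(z_0)-7\varepsilon$. Let $\varepsilon\to0$.

**(ii)** Now $H(t)=o(t)$. Choose a continuous, strictly increasing, unbounded $\tilde H$ with $H(2t)=o(\tilde H(t))$ and $\int_1^\infty\tilde H(t)t^{-2}dt<\infty$. For $j\ge j_0$, with $j_0$ large, define $t_j$ by $\tilde H(t_j)=2^j$. Then
$$H(2t_j)=o(2^j),\qquad\sum_{j\ge j_0}\frac{2^j}{t_j}\le2\int_{t_{j_0}}^\infty\frac{\tilde H(t)}{t^2}\,dt<\infty .$$

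Divide $[-1,1]$ into $2^j$ equal intervals. At the centre of each, place an interval of length $e^{-t_j}$ with uniformly distributed mass $4^{-j}e^{-H(2t_j)}$. Call this measure $\mu_j$, and let $\mu=\sum_{j\ge j_0}\mu_j$.

If $t\le2t_j$, the total mass of $\mu_j$ is at most $2^{-j}e^{-H(t)}$. If $t>2t_j$, then
$$\mu_j(B(z,e^{-t}))\le2\cdot4^{-j}e^{t_j-t}\le2\cdot4^{-j}e^{-t/2}\le C4^{-j}e^{-H(t)} .$$
So (1) holds.

If $x\in[-1,1]$ and $2^{1-j}\le r<2^{2-j}$, then $\mu(B(x,r))\ge4^{-j}e^{-H(2t_j)}$. Thus $r\log\mu(B(x,r))\to0$ uniformly on $[-1,1]$. This implies regularity, by criterion λ\* of Stahl and Totik [ST, Theorem 4.2.7; Si, Theorem 1.13].

The union of the small intervals is a carrier. The set function $1/\log(2/\operatorname{cap})$ is countably subadditive on Borel subsets of $[-1,1]$ [Ra1, Theorem 5.1.4]. Therefore
$$\frac1{\log(2/c_\mu)}\le\sum_{j\ge j_0}\frac{2^j}{t_j},$$
which tends to $0$ as $j_0\to\infty$. ∎

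## 7. Proof of Theorem 2

**(i)** Only (a)⇒(c) needs proof. Let μ be regular and $L>\Delta$. Suppose $v_k$ is a witness for $(E(r_k,L)\cap K)$, and let $G_k$ be as in Section 4.

Choose $A$ with $A\alpha>\beta$. By (F), for large $k$,
$$\lambda\{v_k^{[r_k^A]}>v_k+\eta/2\}\le Cr_k^{A\alpha}<(r_k/4)^\beta .$$
For $x\in G_k$, the set $K\cap B(x,r_k/4)$ lies in $E(r_k,L)\cap K$ and has λ-measure at least $(r_k/4)^\beta$. So it contains a point $x'$ with $v_k^{[r_k^A]}(x')\le-\eta/2$.

Let $G_k'$ be the set of these points. Then $(N(G_k',r_k^A))$ is deficient. By Lemma 3.2, so is $(N(G'_k,r_k))$. But $N(G_k',r_k)\supset N(G_k,r_k/2)$, which contradicts (4).

**(ii)** For $j\ge1$, place closed discs centred at the $2^j$ points $(1+1/j)\zeta$, where $\zeta^{2^j}=1$. Choose the radii so small that:

- all the discs are disjoint;
- those of generation $j$ lie in $1+1/(2j)\le|z|\le1+2/j$;
- their union has capacity less than $1/2$, which is possible by subadditivity as above.

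Give each disc of generation $j$ the uniformly distributed mass $4^{-j}$. The support $K$ is the union of the discs and the unit circle. Every point of $K$ lies in a nondegenerate continuum in $K$, so $V$ is continuous.

Let $P=\sum_{i\le n}p_iz^i$, and choose $j$ with $n<2^j\le2n$. The mean value inequality and Parseval's identity give
$$\|P\|^2_{L^2(\mu)}\ge4^{-j}\sum_{\zeta^{2^j}=1}|P((1+1/j)\zeta)|^2\ge\frac1{2n}\sum_i|p_i|^2 .$$
Hence, for any $\delta>0$, we have $|P(z)|\le2n(1+\delta)^n\|P\|_{L^2(\mu)}$ when $|z|\le1+\delta$. The rest of $K$ lies in finitely many of the discs, and on each of them $|P|\le C_\delta(n+1)\|P\|_{L^2(\mu)}$. So μ has the Bernstein–Markov property.

If $|z|=1$, the disc $B(z,r)$ meets only generations $j\ge1/(2r)$. Its mass is therefore at most $2^{1-1/(2r)}$, which is less than $r^L$ for small $r$. Thus $E(r,L)\cap K$ lies in the union of the discs and has capacity less than $1/2$, whereas $\operatorname{cap}K\ge1$. ∎
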